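\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\CP}{\mathbb{CP}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\DeclareMathOperator{\ph}{ph}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\trf}{trf}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\inj}{inj}

\title{Pontryagin classes of Zoll manifolds of complex projective type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a Zoll manifold homotopy equivalent to $\CP^m$ has the Pontryagin classes of $\CP^m$. For each $m\geq3$, this excludes all but finitely many of the infinitely many homotopy complex projective spaces. It also shows that a simply connected Zoll manifold is diffeomorphic to $S^6$ or $\CP^3$ in dimension $6$, and homeomorphic to a symmetric space in dimensions $10$ and $14$. The proof combines fiberwise Morse theory on path spaces with higher torsion.
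\end{abstract}

\maketitle

\section*{Introduction}

This paper determines the Pontryagin classes of the Zoll manifolds modelled on a complex projective space. A closed connected Riemannian manifold is \emph{Zoll} if all its unit speed geodesics are periodic with the same least period. We do not ask that they be simple. By the Bott--Samelson theorem, a simply connected Zoll manifold has the integral cohomology ring of $S^n$, $\CP^m$, $\mathbb{HP}^m$ or the Cayley plane, called its \emph{type} (\cite{Bo}, \cite{Sa}; see \cite[Chapter 7]{Be} and the introduction of \cite{RW}). These spaces are the only simply connected manifolds known to carry a Zoll metric, and it is an old problem to decide whether there are others.

For the type $\CP^m$ the cohomology ring fixes only the homotopy type. For each $m\geq3$ there are infinitely many smooth manifolds homotopy equivalent to $\CP^m$, with pairwise different Pontryagin classes (\cite{Hs}, \cite{MY}). To our knowledge, none of them had been shown to carry no Zoll metric.

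Our method has a parallel in work of Chataur and Le Borgne \cite{CL}. They study a space fibered over the loop space of a Zoll manifold $M$ in two ways. Fiberwise Morse theory builds it from pieces lying over the unit tangent bundle $UM$, while its fibrations give Serre spectral sequences. The answer comes from comparing the two descriptions. We make such a comparison for a space of paths. Since we need an invariant that sees the smooth structure, we use the higher torsion of Igusa and Klein. Its additivity is analogous to the Morse spectral sequence, and its transfer formula to the Serre spectral sequence.

Let $M$ be Zoll of type $\CP^m$ with period $1$, and let $\varepsilon>0$ be small. Let $\Sigma$ be the manifold of broken geodesics with $N$ segments and energy $(1-\varepsilon)^2$. The end points give maps
\[
\Sigma\stackrel{ev}{\longrightarrow}M\times M\stackrel{pr_1}{\longrightarrow}M .
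\]
The composite is the sphere bundle of $TM^{\oplus N}$, so its torsion records the Pontryagin classes of $M$. Now filter $\Sigma$ by the distance $\rho$ between the end points. The map $ev$ is singular only along a copy of $UM$, which is a critical manifold of $\rho$ of index one at the level $\varepsilon$. On each side of this level $ev$ is a bundle, whose fiber over $(p,q)$ bounds a sublevel set of the energy on the paths from $p$ to $q$.

The difficulty is to identify these two bundles smoothly, because we control neither the number nor the degeneracy of the geodesics from $p$ to $q$. We know only that index plus nullity is at most one for those of length less than $1$. We show that any function with this property gives, by an explicit formula, a metric of negative curvature with convex boundary. By the Cartan--Hadamard theorem, $\Sigma$ is then a linear sphere bundle near the diagonal, and a linear sphere bundle over a circle bundle away from it. The circle bundle depends only on the homotopy type of $M$. Comparing the two values of the torsion gives the main result.

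\begin{thm}\label{main}
Let $M$ be a simply connected Zoll manifold with $H^*(M;\Z)=\Z[x]/(x^{m+1})$ and $\deg x=2$. Then its total Pontryagin class is
\[
p(M)=(1+x^2)^{m+1}.
\]
\end{thm}

Surgery theory turns this into the following classification.

\begin{thm}\label{class}
Let $M$ be a simply connected Zoll manifold.
\begin{enumerate}
\item If $\dim M=6$, then $M$ is diffeomorphic to $S^6$ or to $\CP^3$.
\item If $M$ has type $\CP^m$ with $m=5$, $6$ or $7$, then $M$ is homeomorphic to $\CP^m$. In particular, if $\dim M$ is $10$ or $14$, then $M$ is homeomorphic to a sphere or to a complex projective space.
\item For each $m\geq3$, the Zoll manifolds of type $\CP^m$ fall into finitely many diffeomorphism classes. So do all simply connected Zoll manifolds of a given dimension $n\geq5$ not divisible by $4$.
\end{enumerate}
\end{thm}

\noindent{\bf Remarks.}

(1) The rigidity results known for this type need more than the Zoll condition. Blaschke manifolds, whose injectivity radius equals their diameter, are Zoll. Those of type $\CP^m$ are diffeomorphic to $\CP^m$ by work of Yang \cite{Y} and McKay \cite{Mc}, and a recent preprint proves that all Blaschke manifolds are symmetric \cite{OA}. Yang and McKay use the great circle fibration of a tangent sphere defined by the cut locus, which a Zoll metric does not provide. Li and Song \cite{LS} prove rigidity for Zoll manifolds of type $\CP^m$ with an entire Grauert tube.

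(2) If the manifold of Theorem \ref{main} has a K\"ahler structure, possibly unrelated to the Zoll metric, then it is biholomorphic to $\CP^m$. This follows from the theorem of Hirzebruch, Kodaira and Yau, in the form given in \cite[Theorem 2.1]{Li}.

(3) Parametrized $h$-cobordism theory has been applied to generating functions in symplectic topology, see \cite{EG} and \cite{ACGK}. Bunke \cite{Bu} showed that the higher torsion of a compact group action is governed by Euler characteristics, and the same phenomenon is behind Proposition \ref{far}. The link between handles of small index and partially convex functions, used in Section 2, goes back to Sha \cite{Sh} and Wu \cite{Wu}.

(4) We do not solve the whole problem. Spheres of dimension at least $3$ and the quaternionic and Cayley types have geodesics of larger index, so Section 2 does not apply to them. For $m=4$ and $m\geq8$ the homeomorphism type of a homotopy $\CP^m$ may also depend on Kervaire invariants, which a real characteristic class does not detect.

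\medskip
\noindent Plan of the paper:

\noindent Section 1 describes the energy sublevel sets of the path spaces of $M$.

\noindent Section 2 contains the main tool, the linearization of bundles that carry a function of index at most one.

\noindent Section 3 recalls higher torsion and follows it through a critical level.

\noindent Section 4 computes $p(M)$.

\noindent Section 5 proves Theorem \ref{class}.

\section{Path spaces of a Zoll manifold}

Theorem \ref{main} is trivial for $m=1$. In Sections 1, 3 and 4, $M$ is as in that theorem, with $n=\dim M=2m\geq4$ and with period $1$. We write $\rho$ for the distance function on $M\times M$, and $\gamma_v$ for the geodesic with initial vector $v\in UM$. We fix $\varepsilon$ and $c$ with
\[
0<3\varepsilon<\inj(M),\qquad c=(1-\varepsilon)^2 .
\]
For $v\in U_pM$, periodicity gives
\begin{equation}\label{back}
\gamma_v(1-s)=\exp_p(-sv).
\end{equation}
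So for $0\leq s<3\varepsilon$, a geodesic of length $1-s$ from $p$ ends at distance exactly $s$ from $p$. If $s>0$, each point at distance $s$ is the end of exactly one such geodesic.

\subsection{Morse theory for path spaces}

Let $\Omega_{pq}$ be the space of $H^1$ paths $[0,1]\to M$ from $p$ to $q$. It is connected, with fundamental group $\pi_2(M)=\Z$. Let $E(\gamma)=\int_0^1\|\dot\gamma\|^2$ and $\Omega^a_{pq}=\{E\leq a\}$. The critical points of $E$ are the geodesics, and a geodesic of length $\ell$ has energy $\ell^2$. Its index is the number of conjugate times in $(0,\ell)$, counted with multiplicity, and its nullity is the multiplicity of $\ell$. We use the following standard fact, which allows degenerate geodesics \cite[\S\S16, 17, 22]{Mi}.

\medskip
\noindent{\bf (M)} {\it If $a$ is a regular value and all geodesics in $\Omega_{pq}$ of energy greater than $a$ have index at least $j$, then the pair $(\Omega_{pq},\Omega^a_{pq})$ is $(j-1)$-connected.}

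\begin{lem}\label{null}
For $a<1$, every loop in $\Omega^a_{pp}$ is null-homotopic in $\Omega_{pp}$.
\end{lem}

\begin{proof}
The energy on the free loop space $\mathcal LM$ has no critical value in $(0,1)$. Hence its sublevel set $\{E\leq a\}$ deformation retracts onto the constant loops \cite[\S1.4]{Kl}. As $M$ is simply connected, the given loop is null-homotopic in $\mathcal LM$. The map $\pi_1(\Omega_{pp})\to\pi_1(\mathcal LM)$ is injective, because the evaluation fibration $\mathcal LM\to M$ has a section.
\end{proof}

\subsection{Conjugate points}

The time one map of the geodesic flow on $UM$ is the identity. So all normal Jacobi fields are $1$-periodic, and $1$ is a conjugate time of multiplicity $n-1$. In particular,
\begin{equation}\label{long}
\text{a geodesic of length greater than $1$ has index at least $n-1\geq3$.}
\end{equation}

\begin{lem}\label{conj}
Each $\gamma_v$ has exactly one conjugate time in $(0,1)$. It has multiplicity one and is at most $1-3\varepsilon$.
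\end{lem}

\begin{proof}
The nullity of $\gamma_v|_{[0,1]}$ does not depend on $v$, and $UM$ is connected. So its index $\lambda$ does not depend on $v$ either.

Suppose that $\lambda=0$, and take $q\neq p$ not conjugate to $p$. The geodesics from $p$ to $q$ have index $0$ or at least $3$. Then $\Omega_{pq}$ has the homotopy type of a complex without $1$-cells, which contradicts $\pi_1(\Omega_{pq})=\Z$.

Suppose that $\lambda\geq2$. By \eqref{back}, a geodesic loop at $p$ of energy at least $c$ has length at least $1$, hence index at least $2$. By (M), the map $\pi_1(\Omega^c_{pp})\to\pi_1(\Omega_{pp})$ is onto. This contradicts Lemma \ref{null}. So $\lambda=1$.

Finally, let $0<s<3\varepsilon$. A Jacobi field vanishing at $0$ and at $1-s$ is normal, so it also vanishes at $-s$. Since $s<\inj(M)$, it is zero.
\end{proof}

\subsection{The sublevel sets}

By \eqref{back}, $c$ is a regular value of $E$ on $\Omega_{pq}$ whenever $\rho(p,q)\neq\varepsilon$.

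\begin{proposition}\label{fibers}
If $\rho(p,q)>\varepsilon$, then $\Omega^c_{pq}$ is connected with fundamental group $\Z$. If $0<\rho(p,q)<\varepsilon$, then $\Omega^c_{pq}$ is connected and simply connected.
\end{proposition}

\begin{proof}
In the first case no geodesic from $p$ to $q$ has length in $[1-\varepsilon,1]$. By \eqref{long} and (M), the pair $(\Omega_{pq},\Omega^c_{pq})$ is $2$-connected.

In the second case put $s=\rho(p,q)$. Exactly one geodesic from $p$ to $q$ has length in $[1-\varepsilon,1]$. Its length is $1-s$, so it is nondegenerate of index one by Lemma \ref{conj}. Thus, up to homotopy, $\Omega^1_{pq}$ is $\Omega^c_{pq}$ with one $1$-cell attached. The pair $(\Omega_{pq},\Omega^1_{pq})$ is $2$-connected, again by \eqref{long} and (M). By van Kampen's theorem, the fundamental group of each component of $\Omega^c_{pq}$ injects into $\pi_1(\Omega_{pq})$.

Append to each path the minimal geodesic from $q$ to $p$, dividing the time interval in the ratio $(1-\varepsilon):s$. This is a homotopy equivalence $\Omega_{pq}\to\Omega_{pp}$. It maps $\Omega^c_{pq}$ into $\Omega^a_{pp}$, where $a=(1-\varepsilon+s)^2<1$. By Lemma \ref{null}, each component of $\Omega^c_{pq}$ is therefore simply connected. Since $\Omega^1_{pq}$ is connected and not simply connected, there is only one component.
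\end{proof}

\subsection{Broken geodesics}\label{broken}

Fix an integer $N\geq2$ with $1/N<\inj(M)^2$. Let $\mathcal U$ be the open set of all $z=(z_0,\dots,z_N)\in M^{N+1}$ with $\rho(z_{i-1},z_i)<\inj(M)$ for every $i$. We view $z$ as a broken geodesic, of energy
\[
E(z)=N\sum_{i=1}^N\rho(z_{i-1},z_i)^2 .
\]
Define compact subsets of $\mathcal U$ and an end point map by
\[
P=\{E\leq c\},\qquad \Sigma=\{E=c\},\qquad ev(z)=(z_0,z_N).
\]
The fiber of $P$ over $(p,q)$ is a deformation retract of $\Omega^c_{pq}$. Below energy $1$, the critical points of $E$ on $ev^{-1}(p,q)$ are the geodesics, with the same index and nullity as in $\Omega_{pq}$ \cite[Theorem 16.2]{Mi}.

We regard subsets of $\mathcal U$ as spaces over $M$ by means of $z_0$, and subsets of $M\times M$ by means of $pr_1$. We write $S(\xi)$ and $D(\xi)$ for the sphere and disc bundles of a vector bundle $\xi$.

Transport the vector $\exp_{z_{i-1}}^{-1}(z_i)$ back to $z_0$ along the broken geodesic, and call the result $v_i$. The map $z\mapsto(v_1,\dots,v_N)$ is a diffeomorphism from $\mathcal U$ onto the set $\{\max_i\|v_i\|<\inj(M)\}$ in $TM^{\oplus N}$, and $E=N\sum\|v_i\|^2$. Hence
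\begin{equation}\label{sphere}
\Sigma\cong S(TM^{\oplus N})\quad\text{as smooth bundles over }M .
\end{equation}
Parallel transport also gives
\begin{equation}\label{vertical}
\ker d(ev)=\bigoplus_{i=1}^{N-1}z_i^*TM\cong z_0^*TM^{\oplus(N-1)} .
\end{equation}

Let $C\subset\Sigma$ be the set of unbroken geodesics of length $1-\varepsilon$. It is a subbundle over $M$ isomorphic to $UM$, and it lies over $\{\rho=\varepsilon\}$. The map $ev$ is a submersion on $\mathcal U$, and its restriction to $\Sigma$ is a submersion outside $C$. By Ehresmann's theorem, $P$ is a smooth bundle of compact manifolds with boundary over each of the sets $\{\rho<\varepsilon\}$ and $\{\rho>\varepsilon\}$, with vertical boundary $\Sigma$. Proposition \ref{fibers} gives the fundamental groups of the fibers, and by local triviality this includes the fibers over the diagonal. By Lemma \ref{conj}, every critical point of $E$ in a fiber of $P$ satisfies
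\[
\text{index}+\text{nullity}\leq1 .
\]

\section{Fiberwise Morse theory in index at most one}

In this section $B$ is a compact manifold, possibly with boundary, and $W\to B$ is a smooth bundle. Its fibers $W_b$ are compact connected manifolds with boundary, of dimension at least $2$. We write $\partial^vW$ for the union of their boundaries and $T^vW$ for the vertical tangent bundle. Gradients, Hessians and curvatures are taken along the fibers.

\medskip
\noindent{\bf Condition (I).} There is a smooth function $f:W\to[0,c]$ with $f^{-1}(c)=\partial^vW$ such that every critical point of every $f|_{W_b}$ is an interior point with $\text{index}+\text{nullity}\leq1$.

\subsection{A metric of negative curvature}

\begin{proposition}\label{negative}
Under condition (I), there is a smooth family of Riemannian metrics on the fibers $W_b$ with negative sectional curvature and strictly convex boundary.
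\end{proposition}

\begin{proof}
Choose any fiberwise metric $g_0$, and let $A$ be the self-adjoint endomorphism of $T^vW$ that represents the Hessian of $f$ for $g_0$. The fiberwise critical set is compact. On it, the second smallest eigenvalue of $A$ is therefore at least some $\alpha>0$. Put
\[
g=g_0(e^{-A/\alpha}\,\cdot\,,\,\cdot\,).
\]
At a critical point the Hessian form does not depend on the metric. Its eigenvalues with respect to $g$ are the numbers $\lambda e^{\lambda/\alpha}$, where $\lambda$ runs over the eigenvalues of $A$. All of them exceed $-\alpha$, and all but at most one exceed $\alpha$. So the sum of any two is positive.

From now on we work with $g$. We have shown that the trace $\tr_\sigma\Hess f$ is positive on every vertical $2$-plane $\sigma$ at a critical point. The space of all vertical $2$-planes is compact. Hence there are $\mu_0,\beta>0$ such that
\[
\tr_\sigma\Hess f+\mu\|\nabla f\|^2\geq\beta\qquad\text{for all $\sigma$ and all $\mu\geq\mu_0$.}
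\]

Put $u=e^{\mu f}\geq1$ and $\tilde g=e^{2u}g$. Write $X^\sigma$ and $X^\perp$ for the components of a vector $X$ tangent and normal to $\sigma$. The sectional curvatures of $g$ and $\tilde g$ are related by
\[
e^{2u}\tilde K(\sigma)=K(\sigma)-\tr_\sigma\Hess u-\|(\nabla u)^\perp\|^2 .
\]
We have $\nabla u=\mu u\nabla f$ and $\Hess u=\mu u\Hess f+\mu^2u\,df\otimes df$. Therefore
\begin{align*}
e^{2u}\tilde K(\sigma)
&=K(\sigma)-\mu u\Big(\tr_\sigma\Hess f+\mu\|(\nabla f)^\sigma\|^2+\mu u\|(\nabla f)^\perp\|^2\Big)\\
&\leq K(\sigma)-\mu\beta .
\end{align*}
For large $\mu$ this is negative for all $\sigma$.

The outward unit normal of $\partial W_b$ is $\nabla f/\|\nabla f\|$. If $\mathrm{II}$ is the second fundamental form for $g$, with the sign that is positive on convex domains, then the one for $\tilde g$ is
\[
e^u\big(\mathrm{II}+\mu u\|\nabla f\|\,g\big).
\]
For large $\mu$ this is positive definite on all of $\partial^vW$.
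\end{proof}

\subsection{Linear structures}

\begin{thm}\label{linear}
Suppose that $W\to B$ satisfies condition (I).
\begin{enumerate}
\item If the fibers are simply connected and $s$ is a smooth section of $W\setminus\partial^vW$, then $\partial^vW\cong S(s^*T^vW)$ as smooth bundles over $B$.
\item If the fibers have fundamental group $\Z$, then there is a smooth subbundle $Z\subset W$ with circle fibers such that $\partial^vW\cong S(\xi)$ as smooth bundles over $B$, where $\xi\to Z$ is the normal bundle of $Z$ in $W$.
\end{enumerate}
\end{thm}

\begin{proof}
We use the metrics of Proposition \ref{negative}. By strict convexity, the locally shortest paths in $W_b$ are Riemannian geodesics, and they meet the boundary at most at their ends. A geodesic that reaches the boundary from the interior does so transversally. The space $W_b$ is compact and locally CAT(0), so its universal cover is CAT(0) \cite[Theorem II.4.1]{BH}.

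(1) Every geodesic from $s(b)$ is minimizing, so it reaches the boundary in finite time. Every boundary point is the end of exactly one such geodesic. We thus get a bijection $S(s^*T^vW)\to\partial^vW$ over $B$. By transversality the exit time is a smooth function of $b$ and of the initial vector. There are no conjugate points, so the bijection is a diffeomorphism.

(2) A shortest closed curve representing a generator of $\pi_1(W_b)$ is a closed geodesic $Z_b$ in the interior. It lifts to an axis of a generator of the deck group. This axis is unique, because two axes would bound a flat strip \cite[Theorem II.2.13]{BH}. So $Z_b$ is unique. It is embedded, being the quotient of the axis by the whole deck group.

Since the curvature is negative, $Z_b$ has no nonzero periodic normal Jacobi field. By the implicit function theorem it continues smoothly to closed geodesics of the nearby fibers, and by uniqueness these are the $Z_{b'}$. Hence $Z=\bigcup_bZ_b$ is a smooth subbundle.

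In the universal cover, each point has a unique nearest point on the axis, and a geodesic leaving the axis orthogonally realizes the distance to the axis. This distance is bounded. So every geodesic leaving $Z_b$ orthogonally reaches $\partial W_b$, and every boundary point is the end of exactly one of them. There are no focal points, and we conclude as in (1).
\end{proof}

\section{Higher torsion}

\subsection{Additivity and transfer}

Fix $k\geq1$. For a real vector bundle $\xi$, let $\ph_k(\xi)$ be one half of the component of degree $4k$ of $\mathrm{ch}(\xi\otimes\mathbb C)$. This class is additive in $\xi$. For an oriented plane bundle with Euler class $e$ it equals $e^{2k}/(2k)!$. By Newton's formulas, the classes $\ph_k(\xi)$ for $k\geq1$ determine the real Pontryagin classes of $\xi$.

If $\pi:X\to B$ is a smooth bundle with closed oriented fibers, the transfer is
\[
\trf:H^*(X;\R)\to H^*(B;\R),\qquad \trf(y)=\pi_!\big(y\cup e(T^vX)\big).
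\]
It vanishes when the fibers have odd dimension, and $\trf\circ\pi^*$ is multiplication by the Euler characteristic of the fiber. If the fibers of a bundle $X$ have boundary, we write $\mathcal DX$ for its fiberwise double.

We need only the following properties of the Igusa--Klein torsion \cite{I1}. They are the two axioms of \cite{I2}, which are shown there to hold for this invariant, together with its value on sphere bundles. We have divided the class of \cite{I2} by the nonzero constant $\pm\zeta(2k+1)$.

\begin{thm}[Igusa]\label{igusa}
Let $X\to B$ be a smooth bundle with closed orientable fibers over a closed manifold, such that $\pi_1(B)$ acts trivially on the rational homology of the fiber. There is a class $\tau(X/B)\in H^{4k}(B;\R)$, depending only on the isomorphism class of the smooth bundle and additive under disjoint unions, with the following properties.
\begin{enumerate}
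\item[(T1)] If $B$ is simply connected and $X$ is the union of two subbundles $X_1$ and $X_2$ along their common vertical boundary, then
\[
\tau(X/B)=\tfrac12\tau(\mathcal DX_1/B)+\tfrac12\tau(\mathcal DX_2/B).
\]
\item[(T2)] If $B$ is simply connected and $\xi$ is an oriented vector bundle of rank $r\geq2$ over $X$, then
\[
\tau(S(\xi)/B)=\chi(S^{r-1})\,\tau(X/B)+\trf\,\tau(S(\xi)/X).
\]
\item[(T3)] If $\xi$ is an oriented vector bundle of even rank over $B$, then $\tau(S(\xi)/B)=\ph_k(\xi)$.
\end{enumerate}
\end{thm}

For bundles over our simply connected manifold $M$ we write $\tau(X)=\tau(X/M)$. The next lemma is immediate from (T2) and (T3).

\begin{lem}\label{rules}
Let $X\to M$ have closed orientable fibers, and let $\xi$ be an oriented vector bundle of rank $r\geq2$ over $X$.
\begin{enumerate}
\item If $r$ and the fiber dimension of $X$ are odd, then $\tau(S(\xi))=2\tau(X)$.
\item If $r$ is even, then $\tau(S(\xi))=\trf\,\ph_k(\xi)$. In particular $\tau(X\times S^1)=0$.
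\end{enumerate}
\end{lem}

\subsection{Crossing a critical level}

\begin{lem}\label{cross}
Let $V\to M$ be a submersion with orientable fibers of even dimension, and let $H:V\to\R$ be smooth with $H^{-1}[a,b]$ compact. Suppose that the fiberwise critical points in $H^{-1}[a,b]$ lie on one level $h\in(a,b)$, and form a simply connected bundle $C\to M$ with fibers of odd dimension and of codimension at least $3$. Suppose that each fiber of $C$ is a nondegenerate critical manifold of index one. Then
\[
\tau(H^{-1}(b))=\tau(H^{-1}(a))-2\tau(C).
\]
\end{lem}

\begin{proof}
Since $C$ is simply connected, the negative line bundle is trivial and the positive bundle $\xi$ is orientable. The rank of $\xi$ is even. By the Morse--Bott lemma with parameters, $C$ has a fiberwise tubular neighbourhood in which $H=h-t^2+\|w\|^2$, with $(t,w)\in\R\oplus\xi$. Following a vertical gradient-like flow, we see that the two levels differ by a fiberwise surgery. That is, there is a bundle $Y\to M$ with
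\[
H^{-1}(a)\cong Y\cup\big(S^0\times D(\xi)\big),\qquad
H^{-1}(b)\cong Y\cup\big(D^1\times S(\xi)\big).
\]
The double of $S^0\times D(\xi)$ consists of two copies of $S(\xi\oplus\R)$, and has torsion $4\tau(C)$ by Lemma \ref{rules}(1). The double of $D^1\times S(\xi)$ is $S^1\times S(\xi)$, and has torsion $0$ by Lemma \ref{rules}(2). Now apply (T1) to both levels and subtract.
\end{proof}

\section{Computation of $p(M)$}

We also write $\rho$ for the function $\rho\circ ev$ on $\Sigma$. We put $\Sigma_{\leq r}=\Sigma\cap\{\rho\leq r\}$, and define $\Sigma_{\geq r}$ in the same way. Set
\[
\theta=\ph_k(TM).
\]

\noindent{\bf Strategy of the proof.}

(1) We compute the torsion of $\mathcal D\Sigma_{\leq\varepsilon/2}$ with the first part of Theorem \ref{linear}.

(2) We cross the critical level $\rho=\varepsilon$ and obtain the torsion of $\mathcal D\Sigma_{\leq2\varepsilon}$.

(3) We compute the torsion of $\mathcal D\Sigma_{\geq2\varepsilon}$ with the second part of Theorem \ref{linear}.

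(4) We compare the result with the value of $\tau(\Sigma)$ given by \eqref{sphere}.

\medskip
The restriction of $ev$ to $\Sigma\setminus C$ is a submersion. So in the range $0<\rho<3\varepsilon$, the function $\rho$ has no critical point on the fibers of $\Sigma\to M$ outside $C$. In particular the three pieces above are smooth bundles over $M$.

\subsection{Near the diagonal}

\begin{proposition}\label{near}
We have $\tau(\mathcal D\Sigma_{\leq\varepsilon/2})=2(N-1)\theta$.
\end{proposition}

\begin{proof}
The set $B_0=\{\rho\leq\varepsilon/2\}\subset M\times M$ is isomorphic to $D(TM)$ over $M$. By Section \ref{broken}, the bundle $P|_{B_0}$ satisfies condition (I) with $f=E$ and has simply connected fibers. The minimal geodesics form a smooth interior section. By Theorem \ref{linear}(1) and \eqref{vertical}, $\Sigma_{\leq\varepsilon/2}$ is the sphere bundle of the pull-back of $TM^{\oplus(N-1)}$ to $D(TM)$. Its double is the sphere bundle of the pull-back of the same bundle to $S(TM\oplus\R)$. Since $\chi(S^n)=2$, Lemma \ref{rules}(2) gives the result.
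\end{proof}

\subsection{The critical level}

\begin{proposition}\label{middle}
We have $\tau(\mathcal D\Sigma_{\leq2\varepsilon})=2(N-2)\theta$.
\end{proposition}

\begin{proof}
Fix $p\in M$. We first show that the fiber $C_p$ is a nondegenerate critical manifold of index one for $\rho$ on the fiber $\Sigma_p$.

Write the end point in polar coordinates as $q=\exp_p(-\rho v)$, with $v\in U_pM$ and $\rho$ near $\varepsilon$. By \eqref{back} and Lemma \ref{conj}, the geodesic $\gamma_v|_{[0,1-\rho]}$ is a nondegenerate critical point of $E$ on $ev^{-1}(p,q)$, of index one and energy $(1-\rho)^2$. By the Morse lemma with parameters, near any point of $C_p$ the manifold $\{z\in\mathcal U: z_0=p\}$ has coordinates $(\rho,v,w)$ with
\[
E=(1-\rho)^2+Q(w),
\]
where $Q$ is a nondegenerate quadratic form of index one on $\R^{n(N-1)}$. Then $(v,w)$ are coordinates on $\Sigma_p$ in which $C_p=\{w=0\}$ and
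\[
\rho=1-\sqrt{c-Q(w)}=\varepsilon+\frac{Q(w)}{2(1-\varepsilon)}+O(\|w\|^4).
\]
This proves the claim.

Now let $V=\{z\in\Sigma:\rho<3\varepsilon\}\times\R$, whose fibers over $M$ have the even dimension $nN$. Let $H(z,s)=\rho(z)^2+s^2$. For $r=\varepsilon/2$ and $r=2\varepsilon$, the level $H^{-1}(r^2)$ is the double $\mathcal D\Sigma_{\leq r}$. Between these levels the fiberwise critical set is $C\times\{0\}$, and it is nondegenerate of index one. The bundle $C\cong UM$ is simply connected, and $\tau(C)=\theta$ by (T3). Lemma \ref{cross} and Proposition \ref{near} finish the proof.
\end{proof}

\subsection{Away from the diagonal}

\begin{proposition}\label{far}
We have $\tau(\mathcal D\Sigma_{\geq2\varepsilon})=4(m+1)\,x^{2k}/(2k)!$.
\end{proposition}

\begin{proof}
Let $B_1=\{\rho\geq2\varepsilon\}\subset M\times M$. The diagonal has codimension $n\geq4$. So $B_1$ is simply connected, and $H^2(B_1;\Z)=H^2(M\times M;\Z)$ has the basis $x_1=pr_1^*x$, $x_2=pr_2^*x$.

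The bundle $P|_{B_1}$ satisfies condition (I), and its fibers have fundamental group $\Z$. Theorem \ref{linear}(2) gives a circle bundle $Z\to B_1$ contained in $P$, and an isomorphism $\Sigma_{\geq2\varepsilon}\cong S(\xi)$, where $\xi\to Z$ has the odd rank $n(N-1)-1$. The circle bundle is orientable because $B_1$ is simply connected. By \eqref{vertical}, so is $\xi$. The double of $\Sigma_{\geq2\varepsilon}$ over $M$ is the sphere bundle of the doubled vector bundle over $\mathcal DZ$. The fibers of $\mathcal DZ\to M$ have the odd dimension $n+1$, so Lemma \ref{rules}(1) gives
\begin{equation}\label{one}
\tau(\mathcal D\Sigma_{\geq2\varepsilon})=2\tau(\mathcal DZ).
\end{equation}

Next we identify $Z$. Rotating the circles at constant speed makes it a principal $U(1)$-bundle, with some Euler class $e$. The maps $z_0,z_N:P\to M$ are homotopic, so $x_1-x_2$ pulls back to zero on $Z$. By the Gysin sequence, $x_1-x_2$ is an integer multiple of $e$. As $x_1-x_2$ is indivisible, $e=x_1-x_2$ for a suitable orientation.

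Hence $Z$ is the restriction to $B_1$ of the circle bundle $\widehat Z\to M\times M$ with Euler class $x_1-x_2$. This class vanishes on the diagonal, so $\widehat Z$ is trivial over $\{\rho\leq2\varepsilon\}\cong D(TM)$. Thus $\widehat Z=Z\cup(D(TM)\times S^1)$ over $M$. By (T1) and Lemma \ref{rules}(2),
\begin{equation}\label{two}
\tau(\widehat Z)=\tfrac12\tau(\mathcal DZ)+\tfrac12\tau\big(S(TM\oplus\R)\times S^1\big)=\tfrac12\tau(\mathcal DZ).
\end{equation}

Finally we apply Lemma \ref{rules}(2) to the bundle $pr_1:M\times M\to M$, with fibers oriented by $x_2^m$. Its vertical Euler class is $\chi(M)x_2^m=(m+1)x_2^m$. Therefore
\[
\tau(\widehat Z)=(pr_1)_!\left(\frac{(x_1-x_2)^{2k}}{(2k)!}\,(m+1)x_2^m\right)=(m+1)\frac{x^{2k}}{(2k)!}.
\]
Together with \eqref{one} and \eqref{two}, this proves the proposition.
\end{proof}

\subsection{Comparison of the two descriptions}

\begin{proof}[Proof of Theorem \ref{main}]
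By \eqref{sphere} and (T3), $\tau(\Sigma)=N\theta$. By (T1) and Propositions \ref{middle} and \ref{far},
\[
\tau(\Sigma)=(N-2)\theta+2(m+1)\frac{x^{2k}}{(2k)!}.
\]
Hence
\[
\ph_k(TM)=(m+1)\frac{x^{2k}}{(2k)!}\qquad\text{for all }k\geq1 .
\]
These are also the classes $\ph_k$ of the sum of $m+1$ copies of the plane bundle with Euler class $x$. So $p(M)=(1+x^2)^{m+1}$ in real cohomology. The equality holds integrally because $H^*(M;\Z)$ has no torsion.
\end{proof}

\section{Diffeomorphism and homeomorphism types}

Let $M$ be a simply connected Zoll manifold of type $\CP^m$, with $m\geq3$. The class $x$ is induced by a map $h:M\to\CP^m$, which is a homotopy equivalence. Let $g:\CP^m\to G/O$ be its normal invariant, and let $\bar g:\CP^m\to G/\mathrm{Top}$ be the image of $g$. Up to sign, the stable vector bundle underlying $g$ is $(h^{-1})^*TM-T\CP^m$. By Theorem \ref{main} its total Pontryagin class is $1$.

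We use the following standard facts of surgery theory (\cite{Wa}, \cite{MM}, \cite{KS}).
\begin{enumerate}
\item[(S1)] Since $L_{2m+1}(\Z)=0$, the homotopy class of $g$ determines $M$ up to diffeomorphism, and that of $\bar g$ determines $M$ up to homeomorphism. The trivial class corresponds to $\CP^m$.
\item[(S2)] The surgery obstruction identifies $\pi_{2i}(G/\mathrm{Top})$ with $L_{2i}(\Z)$. For $i$ even this is $\Z$, detected by rational Pontryagin classes. For $i$ odd it is $\Z/2$, detected by the Kervaire invariant. If a map $\CP^i\to G/\mathrm{Top}$ factors through the top cell, its surgery obstruction is the resulting element of $\pi_{2i}(G/\mathrm{Top})$.
\item[(S3)] The surgery obstruction of $\bar g$ on $\CP^m$ vanishes, because $h$ is a homotopy equivalence.
\end{enumerate}

We also need a few stable stems \cite{To}, with the usual Hopf classes $\eta,\nu,\sigma$. We have $\pi_2^s=\Z/2\{\eta^2\}$, $\eta^3\neq0$ and $\pi_4^s=0$. The group $\pi_6(G/O)\cong\pi_6^s=\Z/2$ is generated by $\nu^2$, which has Kervaire invariant one. In $\pi_9^s$ the image of $J$ is $\{0,\eta^2\sigma\}$ and does not contain $\nu^3$, so $\nu^3$ is nonzero in $\pi_9(G/O)$.

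\subsection{The normal invariant on the low skeleta}

\begin{lem}\label{skeleton}
If $m=3$ or $m\geq5$, then $g$ is null-homotopic on $\CP^3$.
\end{lem}

\begin{proof}
A stable vector bundle over $\CP^2$ with $p_1=0$ has $w_2^2=0$, hence $w_2=0$. It is then pulled back from a bundle over $S^4$ with $p_1=0$, so it is trivial. Thus $g|_{\CP^2}$ lifts to $SG$, which as a space is a component of $QS^0$. The reduced stable cohomotopy group $\pi^0_s(\CP^2)$ vanishes, since $\pi_4^s=0$ and $\eta^3\neq0$. So $g$ is null on $\CP^2$ and factors through $\CP^m/\CP^2$. Let $\alpha\in\pi_6(G/O)$ be the restriction of such a factorization to the bottom cell. It suffices to show that $\alpha=0$.

For $m=3$ this follows from (S2) and (S3).

For $m\geq5$, consider $\CP^5/\CP^2=S^6\cup e^8\cup e^{10}$. Since $Sq^2x^3=x^4$, the $8$-cell is attached by $\eta$. Since $\eta^2\neq0$, the map $\pi_9(S^6)\to\pi_9(S^6\cup_\eta e^8)$ is onto. So the $10$-cell is attached to $S^6$ by a multiple $j\nu$, and $j$ is odd because $Sq^4x^3=x^5$. As $\alpha$ extends over this cell, $\alpha\circ j\nu=0$. If $\alpha$ were $\nu^2$, this composite would be $\nu^3\neq0$. So $\alpha=0$.
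\end{proof}

\subsection{Proof of Theorem \ref{class}}

By the Bott--Samelson theorem, a simply connected Zoll manifold whose dimension is not divisible by $4$ is a homotopy sphere or has type $\CP^m$. A homotopy sphere of dimension $n\geq5$ is homeomorphic to $S^n$. There are finitely many of them up to diffeomorphism, and only one for $n=6$ \cite{KM}. So it remains to treat the type $\CP^m$.

(1) For $m=3$, the map $g$ is null by Lemma \ref{skeleton}, and (S1) applies.

(2) Let $m$ be $5$, $6$ or $7$. By Lemma \ref{skeleton}, $g|_{\CP^5}$ factors through $\CP^5/\CP^3$. This space is homotopy equivalent to $S^8\vee S^{10}$, because $Sq^2x^4=0$. The component in $\pi_8(G/O)$ has trivial Pontryagin classes, so it vanishes in $\pi_8(G/\mathrm{Top})$. The map $\pi_{10}(G/O)\to\pi_{10}(G/\mathrm{Top})$ is zero, because the Kervaire invariant of a closed smooth almost framed $10$-manifold vanishes (\cite{K}, \cite{KM}). Hence $\bar g$ is null on $\CP^5$.

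If $m\geq6$, then $\bar g|_{\CP^6}$ factors through $S^{12}$. It is null by (S2), since its Pontryagin classes are trivial. If $m=7$, then $\bar g$ factors through $S^{14}$, and it is null by (S2) and (S3). In each case $\bar g$ is null, so $M$ is homeomorphic to $\CP^m$ by (S1).

(3) The abelian group $[\CP^m,G/O]$ is finitely generated, and $G/O\to BO$ is a rational equivalence. So the elements with trivial Pontryagin classes form a finite subgroup. It contains $g$, and (S1) completes the proof. \qed

\end{document}
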